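\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage[ruled,algo2e]{algorithm2e}
\usepackage{hyperref}

\setlist[enumerate]{itemsep=0.2em,topsep=0.3em}
\setlist[enumerate,1]{label=(\roman*)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand\OPT{\mathrm{OPT}}
\newcommand\MST{\mathrm{MST}}
\newcommand\Ex{\mathbb{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\out}{out}
\newcommand{\symdiff}{\bigtriangleup}

\title{A $(1.5-10^{-13})$-Approximation for Path TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized $(1.5-10^{-13})$-approximation for the Metric Path Traveling Salesman Problem (Path TSP) and for Metric TSP. The best published guarantee for both problems is $1.5-10^{-34}$. It comes from the analysis of maximum entropy spanning trees by Karlin, Klein, and Oveis Gharan, as sharpened by Gurvits, Klein, and Leake. We also sample such a tree, but add two ingredients. First, we delete tree edges that parity correction is likely to replace for free. Second, we exploit that Christofides' algorithm already beats $1.5$ unless an optimal tour is almost a minimum spanning tree. Together, these ingredients remove the cases in which the earlier analysis relies on events of tiny probability, and they lead to a much shorter proof.
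\end{abstract}

\section{Introduction}

An instance of the Metric Traveling Salesman Problem (TSP) consists of finitely many vertices and symmetric nonnegative lengths $\ell$ that obey the triangle inequality. One asks for a shortest Hamiltonian cycle, whose length we call $\OPT$. In Path TSP one asks instead for a shortest Hamiltonian path between two prescribed vertices. Christofides~\cite{Chr} and Serdyukov~\cite{Ser} gave a $1.5$-approximation for TSP. For Path TSP, a long line of work led to the same ratio, which was finally reached by Zenklusen~\cite{Zen}. Traub, Vygen, and Zenklusen~\cite{TVZ} then showed that the two problems are equally approximable, up to an arbitrarily small error. Hence the breakthrough of Karlin, Klein, and Oveis Gharan~\cite{KKO}, who went below $1.5$ for TSP, also applies to Path TSP. Table~\ref{tab:prev} lists the main steps.

\begin{table}[h]
\centering
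\begin{tabular}{ll}
Reference & Ratio\\ \toprule
Hoogeveen~\cite{Hoo} & $1.667$\\
An, Kleinberg, and Shmoys~\cite{AKS} & $1.618$\\
Seb\H{o} and van Zuylen~\cite{SvZ} & $1.529$\\
Traub and Vygen~\cite{TV} & $1.5+\epsilon$\\
Zenklusen~\cite{Zen} & $1.5$\\
Karlin, Klein, and Oveis Gharan~\cite{KKO,KKOdet}, with~\cite{TVZ} & $1.5-10^{-36}$\\
Gurvits, Klein, and Leake~\cite{GKL}, with~\cite{TVZ} & $1.5-10^{-34}$
\end{tabular}
\caption{Earlier guarantees for Path TSP (rounded). A recent preprint of Song~\cite{Song}, which we have not checked, announces about $1.5-10^{-30}$ for TSP.}
\label{tab:prev}
\end{table}

These algorithms start from a spanning tree and repair its degree parities with a join. For a vertex set $Q$ of even size, a \emph{$Q$-join} is an edge set $J$ whose set $\odd(J)$ of odd-degree vertices equals $Q$. Write $\delta(U)$ for the set of edges leaving $U$. By a theorem of Edmonds and Johnson~\cite{EJ}, there is a $Q$-join of length at most $\ell(y)\coloneqq\sum_e \ell(e)y(e)$ for every vector $y\geq 0$ with
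\begin{equation}\label{eq:join}
y(\delta(U))\geq 1\qquad\text{whenever $|U\cap Q|$ is odd.}
\end{equation}
Let $x^*$ be an optimal solution of the Held-Karp relaxation
\[
\min\bigl\{\ell(x) \bigm| x\geq 0,\ x(\delta(v))=2 \text{ for all vertices } v,\ x(\delta(U))\geq 2 \text{ for all proper nonempty } U\bigr\}.
\]
Wolsey~\cite{Wol} observed that $x^*/2$ satisfies~\eqref{eq:join} for every $Q$. So parity correction never costs more than $\OPT/2$.

\subsection{Further discussion on prior results and motivation}

The algorithm of~\cite{KKO} follows~\cite{AGMOS,OSS} and samples the tree from the maximum entropy distribution with marginals $x^*$. Its analysis lowers $x^*/2$ on edges whose nearby small cuts are crossed an even number of times. It then raises other edges to restore the constraints that this violates. The small cuts are arranged in a hierarchy, and the difficulty is to show that the increases cost less than the decreases save.

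This is hardest where cycle-like parts of the hierarchy meet parts with few children that are not cycle-like. To handle them, \cite{KKO} uses several joint parity events for which only probabilities of order $10^{-9}$ are proved~\cite{GKL}. The final gain is quadratic in this probability. Gurvits, Klein, and Leake point out that going beyond roughly $10^{-31}$ may require changes to other parts of the argument. See~\cite{TVbook} for an exposition of the method.

\subsection{Our results}

A randomized $\alpha$-approximation is an algorithm whose output has expected length at most $\alpha$ times the optimum.

\begin{theorem}\label{thm:path}
There is an efficient randomized $(1.5-10^{-13})$-approximation for Path TSP.
\end{theorem}

Theorem~\ref{thm:path} follows from our result for tours.

\begin{theorem}\label{thm:tsp}
There is an efficient randomized $(1.5-1.5\cdot10^{-13})$-approximation for TSP.
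\end{theorem}

We never show that the join is cheap on the hard parts just described. Instead, we show that these parts contain tree edges that can be \emph{deleted} at a profit. The deletion makes a small cut odd, so the join has to cross it, and with probability above $1/2$ it does so in a way that restores connectivity. If the hard parts carry noticeable length, deletion alone beats $1.5$. Otherwise we can afford to ignore them.

We also use that a minimum spanning tree may be assumed to have length almost $\OPT$. This makes the lengths within each part of the hierarchy nearly uniform. In parts with many children, it then suffices to find a few pairs of simultaneously even cuts.

Several ideas come from earlier work. From~\cite{KKO} we take the overall decrease-and-repair scheme, the use of an optimal tour to restrict attention to intervals, the separate treatment of cuts that are crossed on both sides, and the flow argument behind Lemma~\ref{lem:event}. We prove the versions that we need. Removing edges in connection with parity correction goes back to M\"omke and Svensson~\cite{MS} for graph metrics. Our deletion step is closest to that of Seb\H{o} and van Zuylen~\cite{SvZ}, who delete edges in $s$-$t$ cuts for Path TSP.

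\subsection{Organization of the paper}

Section~\ref{sec:approach} presents the algorithm and the deletion step. It derives Theorems~\ref{thm:path} and~\ref{thm:tsp} from a dichotomy, Theorem~\ref{thm:dichotomy}. Section~\ref{sec:hierarchy} builds the hierarchy and shows when deletion helps. Section~\ref{sec:join} constructs a cheap join in the remaining case.

\section{Our approach}\label{sec:approach}

Consider a TSP instance with at least three vertices. Let $\MST$ be the length of a minimum spanning tree, and put $\Delta\coloneqq\OPT-\MST$. Christofides' tour has length at most $1.5\,\OPT-\Delta$.

As in~\cite{KKO}, we split one vertex into two copies $s$ and $t$ at distance $0$. Each copy receives half of the $x^*$-value of every edge at that vertex. Call the resulting vector $x$ and the new vertex set $V$. Let $W\coloneqq V\setminus\{s,t\}$, and let $E$ consist of all pairs in $V$ except $\{s,t\}$. Then $x$ lies in the spanning tree polytope of $(V,E)$ and $\ell(x)\leq\OPT$. Every spanning tree of $(V,E)$ has length at least $\MST$.

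For $F\subseteq E$ let $Q_F\coloneqq\odd(F)\symdiff\{s,t\}$. If $J$ is a $Q_F$-join and $F+J$ is connected, then identifying $s$ with $t$ and shortcutting gives a tour of length at most $\ell(F)+\ell(J)$. Joins may use the free edge $\{s,t\}$. Therefore~\eqref{eq:join} needs to be checked only for sets $U\subseteq W$ with $|F\cap\delta(U)|$ odd. In particular, $x/2$ is feasible for every $F$.

We write $E[U]$ for the edges inside $U$, and $x(A,B)$ for the total $x$-value of the edges between disjoint sets $A$ and $B$. For nonempty $U\subseteq V$ and $\emptyset\neq C\subsetneq S\subseteq W$, define
\[
\slk(U)\coloneqq|U|-1-x(E[U])\geq0,\qquad \out(C,S)\coloneqq x(\delta(C)\cap\delta(S)).
\]
We call $\slk(U)$ the \emph{slack} of $U$. For $U\subseteq W$, the degree constraints give $x(\delta(U))=2+2\slk(U)$. Throughout the paper,
\[
\sigma\coloneqq10^{-3}.
\]

\begin{definition}[Gadget]\label{def:gadget}
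Let $T$ be a spanning tree of $(V,E)$. A \emph{gadget} is a pair $(C,S)$ with $\emptyset\neq C\subsetneq S\subseteq W$, $\slk(C),\slk(S)\leq\sigma$, and $\out(C,S)<1$, such that
\begin{enumerate}
\item $T[S]$ is connected,
\item $T$ has exactly one edge $e$ between $C$ and $S\setminus C$, called the \emph{inner edge}, and
\item $T$ has exactly one edge in $\delta(C)\cap\delta(S)$.
\end{enumerate}
Its \emph{value} is $(1-\out(C,S))\,\ell(e)$. Gadgets $(C,S)$ and $(C',S')$ with $|S'|\leq|S|$ are \emph{compatible} if $S'$ is contained in one of $C$, $S\setminus C$, and $V\setminus S$. Let $g(T)$ be the largest total value of a family of pairwise compatible gadgets.
\end{definition}

\begin{lemma}\label{lem:delete}
Given $T$, one can efficiently find a tour of length at most $\ell(T)+\ell(x)/2-g(T)/2$.
\end{lemma}

\begin{proof}
Subsets of $W$ with slack at most $\sigma$ are cuts of $x^*$-value at most $2.002$. There are polynomially many, and they can be listed efficiently~\cite{NNI}. We find a family of value $g(T)$ by dynamic programming in order of increasing $|S|$. The best family with top gadget $(C,S)$ consists of this gadget and of best families inside $C$ and inside $S\setminus C$. To find the best family inside a given set, we choose top gadgets with disjoint sets $S'$. These sets are subtrees of $T$, so this is a maximum weight stable set problem in a chordal graph, which can be solved efficiently~\cite{Fra}.

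Let $(C,S)$ be in the family. If the edge of $T$ in $\delta(C)\cap\delta(S)$ is the inner edge of another gadget of the family, draw an arc to that gadget. By compatibility, arcs lead to larger sets $S$, so they form a forest. Two-color the forest and keep the color class $\mathcal G$ of larger value. This value is at least $g(T)/2$.

Let $F$ arise from $T$ by deleting the inner edges of all gadgets in $\mathcal G$. Then $|F\cap\delta(C)|=1$ for each $(C,S)\in\mathcal G$. Modify $\ell$ as follows: for each $(C,S)\in\mathcal G$ with inner edge $e$, add $2\ell(e)$ to the length of every edge in $\delta(C)\cap\delta(S)$. Let $J$ be a shortest $Q_F$-join for the modified lengths. Since $x/2$ is feasible, the modified length of $J$ is at most
\[
\ell(x)/2+\sum_{(C,S)\in\mathcal G}\out(C,S)\,\ell(e).
\]
For each gadget in $\mathcal G$ such that $J$ meets $\delta(C)\cap\delta(S)$, add two copies of its inner edge to $F+J$. The modified lengths pay for these copies. The resulting multigraph $H$ has the correct parities and length at most $\ell(T)+\ell(x)/2-g(T)/2$.

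It remains to show that $H$ is connected. We prove by induction on $|S|$ that $H[S]$ is connected for every $(C,S)\in\mathcal G$. Both $T[C]$ and $T[S\setminus C]$ are trees. Every deleted edge in one of them belongs to a gadget contained in the same set. So $H[C]$ and $H[S\setminus C]$ are connected by induction. By parity, $J$ has an edge in $\delta(C)$. Either this edge joins $C$ to $S\setminus C$, or we added the inner edge back. This completes the induction. The ends of every deleted edge are thus connected in $H$, and so $H$ is connected.
\end{proof}

Let $\mu$ be the maximum entropy distribution over spanning trees of $(V,E)$ with marginals $x$. One can efficiently sample from a distribution within any fixed total variation distance of $\mu$ (see~\cite{SV} and~\cite{KKO}). We use distance $10^{-14}$ in Algorithm~\ref{alg:main}.

\begin{algorithm2e}[h]
\begin{enumerate}[label=\arabic*.,leftmargin=1em,rightmargin=2em]
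\item Compute Christofides' tour.
\item Compute $x$, and sample a spanning tree $T$ from $\mu$.
\item Compute the tour obtained from $T$ and a shortest $Q_T$-join.
\item Compute the tour of Lemma~\ref{lem:delete} for $T$.
\item Return the shortest of the three tours.
\end{enumerate}
\caption{A $(1.5-1.5\cdot 10^{-13})$-approximation for TSP}
\label{alg:main}
\end{algorithm2e}

Let $j(T)$ be the length of a shortest $Q_T$-join. The following theorem is proved in Sections~\ref{sec:hierarchy} and~\ref{sec:join}.

\begin{theorem}\label{thm:dichotomy}
Suppose that $\Delta\leq2\cdot10^{-13}\,\OPT$, and let $T\sim\mu$. Then
\[
\Ex[g(T)]\geq4\cdot10^{-13}\,\OPT\qquad\text{or}\qquad\Ex[j(T)]\leq(0.5-1.8\cdot10^{-13})\,\OPT.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:tsp}]
If $\Delta>2\cdot10^{-13}\,\OPT$, Christofides' tour is good enough. Otherwise we use $\Ex[\ell(T)]=\ell(x)\leq\OPT$. By Theorem~\ref{thm:dichotomy} and Lemma~\ref{lem:delete}, one of the other two tours has expected length at most $(1.5-1.8\cdot10^{-13})\,\OPT$. The length of the output always lies between $\OPT$ and $1.5\,\OPT$. Hence approximate sampling changes its expectation by less than $10^{-14}\,\OPT$.
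\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
For every fixed $\epsilon>0$, the reduction of~\cite{TVZ} turns an $\alpha$-approximation for TSP into an $(\alpha+\epsilon)$-approximation for Path TSP, using polynomially many calls. We take $\epsilon=10^{-14}$. By Markov's inequality, Algorithm~\ref{alg:main} achieves ratio $1.5-1.4\cdot10^{-13}$ with constant probability. By repeating it, we ensure that all calls achieve this ratio with probability at least $1-10^{-14}$. We return the better of the resulting path and the $1.5$-approximate path of~\cite{Zen}.
\end{proof}

\section{A hierarchy of near-minimum cuts}\label{sec:hierarchy}

From now on, $\Delta\leq2\cdot10^{-13}\,\OPT$ and $T\sim\mu$. Everything that follows is used only in the analysis. We fix an optimal tour and view it as a Hamiltonian $s$-$t$ path $P\subseteq E$, running from left to right. An \emph{interval} is a nonempty set of consecutive vertices of $P$ contained in $W$. The two edges of $P$ that leave an interval are its \emph{end edges}. A set $U\subseteq W$ is \emph{odd} or \emph{even} according to the parity of $|T\cap\delta(U)|$.

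\subsection{Basic tools}

The expected number of components of $T[U]$ is $1+\slk(U)$. So $T[U]$ is disconnected with probability at most $\slk(U)$. The definitions give, for disjoint $A,B$ and for $C\subsetneq S\subseteq W$,
\begin{align}
x(A,B)&=1+\slk(A)+\slk(B)-\slk(A\cup B),\label{eq:between}\\
\out(C,S)&=2+2\slk(C)-x(C,S\setminus C)=1+\slk(C)-\slk(S\setminus C)+\slk(S).\label{eq:out}
\end{align}
Two subsets $A,B$ of $W$ \emph{cross} if they intersect and neither contains the other. In that case, submodularity and symmetry of the cut function show that each of $A\cap B$, $A\cup B$, $A\setminus B$, and $B\setminus A$ has slack at most $\slk(A)+\slk(B)$.

The distribution $\mu$ is a limit of weighted uniform spanning tree distributions, and it is strongly Rayleigh~\cite{BBL}. We need three known facts. For the first two, see~\cite[Section~2]{KKO}. The third is~\cite[Theorem~2.6]{GKL}.
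\begin{enumerate}[label=(F\arabic*)]
\item\label{F:bern} Under a strongly Rayleigh distribution, the number of sampled elements in a fixed set is distributed as a sum of independent Bernoulli variables.
\item\label{F:cond} Let $\slk(S)<1$, and condition $\mu$ on $T[S]$ being connected. Then $T\cap E[S]$ and $T\setminus E[S]$ are independent and strongly Rayleigh. Marginals can only increase on $E[S]$ and only decrease elsewhere. The total change is $\slk(S)$ on each of the two sides.
\item\label{F:gkl} Let $X_1,\dots,X_m$ count the elements of a strongly Rayleigh sample in disjoint sets. Let $\kappa\in\mathbb Z_{\geq0}^m$ and $\epsilon>0$. If $|\sum_{i\in I}(\Ex[X_i]-\kappa_i)|\leq1-\epsilon$ for all $I\subseteq\{1,\dots,m\}$, then
\[
\Pr[X_i=\kappa_i\text{ for all }i]\geq\epsilon^m\prod_{i:\,\kappa_i>0}\frac1{\mathrm e\sqrt{\kappa_i}}.
\]
\end{enumerate}
We also use repeatedly that a nonnegative integer random variable $Y$ satisfies $\Pr[Y\geq2]\leq\Ex[Y]-1+\Pr[Y=0]$.

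\begin{lemma}\label{lem:parity}
Let $X$ be a sum of independent Bernoulli variables whose mean has distance at least $d$ from every odd integer. Then $\Ex[(-1)^X]\geq-\mathrm e^{-2d}$.
\end{lemma}

\begin{proof}
Let $p_i$ be the success probabilities, so that $\Ex[(-1)^X]=\prod_i(1-2p_i)$. If this product is negative, an odd number of the $p_i$ exceed $1/2$. Then $\sum_i\min\{p_i,1-p_i\}\geq d$, and the product has absolute value at most $\mathrm e^{-2d}$.
\end{proof}

A \emph{hierarchy} is a laminar family that contains $V$, $W$, and all singletons. Its members of size at least two are its \emph{nodes}. The \emph{children} of a node $S$ are the maximal members properly contained in $S$. Let $E_S$ be the set of edges between different children of $S$. These sets partition $E$. Put $P_S\coloneqq P\cap E_S$ and $L_S\coloneqq\sum_{e\in E_S}x(e)\ell(e)$. Let $M_S$ be the least length of a subset of $E_S$ that connects the children of $S$.

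Suppose that all nodes other than $V$ are intervals. Then $P_S$ connects the children of $S$ in a path, so $M_S\leq\ell(P_S)$. Moreover, $\sum_SM_S$ is the length of a spanning tree. Hence
\begin{equation}\label{eq:excess}
\sum_SM_S\geq\MST\qquad\text{and}\qquad\sum_S\bigl(\ell(P_S)-M_S\bigr)\leq\Delta.
\end{equation}
For $\theta\geq0$, merge children of $S$ that are joined by an edge of length at most $\theta$. Call the resulting sets the \emph{$\theta$-classes} of $S$, and let $k_S(\theta)$ be their number. By Kruskal's algorithm, $M_S=\int_0^\infty(k_S(\theta)-1)\,d\theta$. The edges between different $\theta$-classes are longer than $\theta$. Their total $x$-value is $k_S(\theta)-1+\sum_R\slk(R)-\slk(S)$, where $R$ ranges over the classes. Integrating gives
\begin{equation}\label{eq:kruskal}
L_S\geq(1-\slk(S))\,M_S+\int_{\{\theta:\,k_S(\theta)\geq2\}}\ \sum_{\text{$\theta$-classes }R}\slk(R)\,d\theta.
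\end{equation}

\subsection{Near-minimum intervals}

Let $\eta\coloneqq10^{-8}$. An interval is \emph{near-minimum} if its slack is at most $\eta$. An interval $X$ is \emph{right-anchored} if some interval of slack at most $2\eta$ has its first vertex in $X$ and its last vertex to the right of $X$. \emph{Left-anchored} is defined symmetrically. A near-minimum interval that is anchored on both sides is \emph{flanked}. Let $\cN$ be the family of near-minimum intervals that are not flanked.

Flanked intervals are rarely odd, in the following strong sense.

\begin{lemma}\label{lem:flanked}
For each $e\in P$ there is an event ``$e$ fails'', of probability at most $16\eta$, such that every odd flanked interval has a failing end edge.
\end{lemma}

\begin{proof}
For a flanked interval $X$, let $Y^+(X)$ and $Y^-(X)$ count the edges of $T$ from $X$ to vertices on its right and on its left. If the interval that anchors $X$ on the right is connected in $T$, then $Y^+(X)\geq1$. So $\Pr[Y^+(X)=0]\leq2\eta$, and the same holds for $Y^-(X)$. The two means add up to at most $2+2\eta$. Hence $\Ex[Y^+(X)]\leq1+4\eta$ and $\Pr[Y^+(X)\geq2]\leq6\eta$.

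The flanked intervals with right end edge $e$ form a chain, and $Y^+$ is monotone along it. Apply the first bound to the smallest member of the chain and the second bound to the largest. This shows that, with probability at least $1-8\eta$, all members have $Y^+=1$. The same holds for $Y^-$ and the flanked intervals with left end edge $e$. Say that $e$ fails if one of these two statements is violated. If neither end edge of $X$ fails, then $|T\cap\delta(X)|=2$.
\end{proof}

If the children of a node $S$ are ordered as $C_1,\dots,C_k$, a \emph{split} of $S$ is a pair $(C_1\cup\dots\cup C_i,\ C_{i+1}\cup\dots\cup C_k)$ with $1\leq i<k$. The two sets are its \emph{sides}. Children that are intervals are ordered along $P$.

\begin{lemma}\label{lem:base}
There is a hierarchy $\cH_0$, some of whose nodes are called \emph{polygons}, with the following properties.
\begin{enumerate}
\item All nodes except $V$ are intervals, and all members have slack at most $4\eta$.
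\item In a polygon, every side of a split and every union of two consecutive children has slack at most $4\eta$.
\item Every $X\in\cN\setminus\{W\}$ is a side of a split of a polygon, or a child of a node $S\subseteq W$ that is not a polygon.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $X,Y\in\cN$ cross and that $X$ starts first. Then $X$ is right-anchored and $Y$ is left-anchored. Neither is flanked, so an interval plays the same role, \emph{left} or \emph{right}, in all of its crossings. Let $X$ and $X'$ be left intervals that cross the same $Y$. If $X'$ started before $X$, then $X'\setminus Y$ would anchor $X$ on the left. So $X$ and $X'$ have the same first vertex. Symmetrically, two right intervals that cross the same interval have the same last vertex.

Consider a connected component, with at least two members, of the crossing relation on $\cN$. By the above, its members are prefixes and suffixes of one interval $S$, and $S$ is the union of any crossing pair. We call $S$ a polygon. Cut $S$ after each left member and before each right member, and call the pieces \emph{atoms}. At each cut, one side is a member, and the other side is the difference of two crossing members. So $S$ and both sides have slack at most $2\eta$. An atom, or a union of two consecutive atoms, is either a side or the intersection of two crossing sides. Its slack is therefore at most $4\eta$.

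Let $X\in\cN$ be outside the component. Suppose that $X$ meets $S$ but does not lie in a single atom. Then $X$ meets some member without being contained in it. As $X$ crosses no member, it contains this member. It then contains each member that crosses this one, and hence contains $S$. So $X$ is disjoint from $S$, lies in an atom, or contains $S$. Apply this to the members of two components, and recall that the members of each component are linked by overlaps. It follows that two polygons are disjoint, or one lies in an atom of the other.

Let $\cH_0$ consist of the polygons, their atoms, the members of $\cN$ that cross no other member, $V$, $W$, and the singletons. This family is laminar, and the children of a polygon are its atoms. Properties (i) and (ii) have been shown. For (iii), note that an atom that is neither first nor last is anchored on both sides by sides of splits. It therefore does not belong to $\cN$.
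\end{proof}

\subsection{Making lengths uniform}

This is the main place where we use that $\Delta$ is small. Write $\slk_1(U)\coloneqq\min\{\slk(U),1\}$.

\begin{lemma}\label{lem:uniform}
There is a hierarchy $\cH\supseteq\cH_0$ in which all nodes except $V$ are intervals and the polygons keep their children, with the following property. Call the nodes other than $V$ and the polygons \emph{free}. Each free node $Q$ has a \emph{height} $h(Q)\geq0$ such that $h(Q)\leq\ell(e)\leq1.1\,h(Q)$ for all $e\in P_Q$, and
\begin{equation}\label{eq:err}
\sum_{Q\text{ free}}h(Q)\Bigl(\slk_1(Q)+\sum_{C\text{ child of }Q}\slk_1(C)\Bigr)\leq85\eta\,\OPT.
\end{equation}
\end{lemma}

\begin{proof}
Let $S\subseteq W$ be a node of $\cH_0$ that is not a polygon. Cutting $S$ at the edges of $P_S$ that are longer than $\theta$ partitions $S$ into intervals, its \emph{$\theta$-runs}. Let $f(\theta)$ be the sum of $\slk_1(R)$ over all $\theta$-runs $R$ of all such nodes $S$ that have at least two $\theta$-runs.

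Every $\theta$-class is a union of $\theta$-runs. Sum~\eqref{eq:kruskal} over all nodes of $\cH_0$. This shows that the runs that are classes contribute at most $\ell(x)-(1-4\eta)\MST\leq\Delta+4\eta\,\OPT$ to $\int f$. The number of other runs of $S$ is at most twice the difference between the numbers of runs and classes. This difference integrates to $\ell(P_S)-M_S$. By~\eqref{eq:excess}, we get $\int_0^\infty f(\theta)\,d\theta\leq4\eta\,\OPT+3\Delta$.

Put $\theta_i\coloneqq1.1^{i+z}$ for $i\in\mathbb Z$. The average of $\sum_i\theta_if(\theta_i)$ over $z\in[0,1)$ is $\int f/\ln1.1$. Fix $z$ such that
\[
\sum_i\theta_if(\theta_i)\leq10.5\,(4\eta\,\OPT+3\Delta)\leq42.1\,\eta\,\OPT.
\]
Obtain $\cH$ by adding all $\theta_i$-runs to $\cH_0$.

Let $Q$ be a free node. It is a union of at least two children of a node $S$ of $\cH_0$. If all edges of $P_Q$ have length $0$, put $h(Q)\coloneqq0$. Otherwise, there is an $i$ such that $Q$ is a $\theta_{i+1}$-run of $S$ whose children are $\theta_i$-runs of $S$. All edges of $P_Q$ then have lengths in $(\theta_i,\theta_{i+1}]$, and we put $h(Q)\coloneqq\theta_i$.

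In~\eqref{eq:err}, the children contribute at most $42.1\,\eta\,\OPT$. The terms $\slk_1(Q)$ with $Q\neq S$ contribute at most $42.1\,\eta\,\OPT/1.1$. Those with $Q=S$ contribute at most $4\eta\,\OPT$.
\end{proof}

\subsection{Peeling nodes with few children}

Let $K\coloneqq1500$ and $\zeta\coloneqq6\cdot10^{-8}$. A free node is \emph{large} if it has more than $K$ children. A free node that is not large is \emph{loose} if its own slack and the slacks of its children add up to more than $0.9\sigma$.

To every other free node $Q$ we apply the following procedure, starting with $R=Q$. While $R$ consists of at least three children of $Q$, remove from $R$ a child $C$ with $\out(C,R)\geq1-\zeta$. There is one restriction. If exactly three children remain, and they include both the first and the last child of $Q$, then only one of these two may be removed. If at some point no child can be removed, $Q$ is \emph{stuck}. Otherwise the procedure ends with two children, and $Q$ is \emph{peeled}.

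By~\eqref{eq:out}, removing $C$ increases $\slk(R)$ by at most $\slk(C)+\zeta$. So $\slk(R)\leq0.9\sigma+K\zeta\leq\sigma$ throughout the procedure.

Stuck nodes are the hard parts mentioned in the introduction. They give rise to gadgets.

\begin{lemma}\label{lem:stuck}
If $\sum_{Q\text{ stuck}}h(Q)\geq10^{-4}\,\OPT$, then $\Ex[g(T)]\geq4\cdot10^{-13}\,\OPT$.
\end{lemma}

\begin{proof}
Let $Q$ be stuck at the set $R$. We claim that some child $C\subseteq R$, with $a\coloneqq\out(C,R)$, satisfies
\[
a<1-\zeta\qquad\text{and}\qquad a-2\slk(C)\geq1.33\cdot10^{-3}.
\]
The values $\out(C,R)$ add up to at least $2$. If all of them are below $1-\zeta$, averaging gives a child with $a-2\slk(C)\geq(2-2\sigma)/K$, as claimed. Otherwise the restriction applies, and the first and last child both have values below $1-\zeta$. The third child has value at most $1+2\sigma$ by~\eqref{eq:out}. So the first or the last child has $a\geq0.49$, and the claim holds again.

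Condition on $T[R]$ being connected, which has probability at least $1-\sigma$, and use~\ref{F:cond}. The number of edges of $T$ between $C$ and $R\setminus C$ is at least $1$, and its mean is at most $2+2\slk(C)-a+\sigma$. So it equals $1$ with probability at least $a-2\slk(C)-\sigma$. Independently, $|T\cap\delta(C)\cap\delta(R)|$ has its mean in $[a-\sigma,1]$. By~\ref{F:gkl}, it equals $1$ with probability at least $(a-\sigma)/\mathrm e$. Therefore
\[
(1-a)\Pr[(C,R)\text{ is a gadget}]\geq(1-a)(1-\sigma)\bigl(a-2\slk(C)-\sigma\bigr)\frac{a-\sigma}{\mathrm e}\geq5\cdot10^{-9}.
\]
For the last step, if $a\leq1/2$ use $1-a\geq1/2$. If $a>1/2$, use $1-a\geq\zeta$ and note that the other factors multiply to at least $0.09$.

The inner edge lies in $E_Q$, so its length is at least $m_Q\coloneqq\min_{e\in E_Q}\ell(e)$. A shortest edge of $E_Q$ can replace some edge of $P_Q$ in connecting the children of $Q$. Hence $h(Q)-m_Q\leq\ell(P_Q)-M_Q$. Gadgets that come from different nodes are compatible, because $\cH$ is laminar. With~\eqref{eq:excess} we obtain $\Ex[g(T)]\geq5\cdot10^{-9}\,(10^{-4}\,\OPT-\Delta)$.
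\end{proof}

\section{Cheap parity correction}\label{sec:join}

By Lemma~\ref{lem:stuck}, it remains to prove the second alternative of Theorem~\ref{thm:dichotomy} under the assumption
\begin{equation}\label{eq:fewstuck}
\sum_{Q\text{ stuck}}h(Q)<10^{-4}\,\OPT.
\end{equation}

Free nodes that are not peeled are called \emph{plain}. So a plain node is large, loose, or stuck. For each peeled node $Q$, add to $\cH$ all sets $R$ that occur in its peeling. This replaces $Q$ by a chain of nodes with two children each, whose sets $E_R$ partition $E_Q$. The new nodes need not be intervals.

The nodes of these chains (including $Q$) and the polygons are the \emph{cycle nodes}. When we speak of the children, the splits, or the set $E_S$ of a cycle node $S$, we refer to the enlarged hierarchy. In a cycle node, all of the following have slack at most $\sigma$: the node itself, each child, each side of a split, and each union of two consecutive children.

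\subsection{A good event for each cycle node}

Let $S$ be a cycle node with first child $C_1$. Put $H_1\coloneqq\delta(C_1)\cap\delta(S)$ and $H_2\coloneqq\delta(S)\setminus H_1$. Let $p\coloneqq1/50$. The next lemma is a quantitative form of the marginal-preserving conditioning of~\cite{KKO}.

\begin{lemma}\label{lem:event}
There is a function $\psi_S(T)\in[0,1]$ with $\Ex[\psi_S]=p$ such that the following holds under the probability measure $\Pr_S$ with density $\psi_S/p$.
\begin{enumerate}
\item $T[S]$ is distributed as under $\mu$ conditioned on $T[S]$ being connected, and it is independent of $T\cap\delta(S)$.
\item $T\cap\delta(S)$ consists of one edge of $H_1$ and one edge of $H_2$.
\item $\Pr_S[e\in T]\leq1.2\,x(e)$ for every $e\in\delta(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x'$ be the vector of marginals conditioned on $T[S]$ being connected. By~\eqref{eq:out} and~\ref{F:cond}, we have $x'(H_i)\in[1-\sigma,1+2\sigma]$ and $x'(\delta(S))\in[2,2+2\sigma]$. For $e\in H_1$ and $f\in H_2$, let $w(e,f)$ be the probability under $\mu$ that $T[S]$ is connected and $T\cap\delta(S)=\{e,f\}$.

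Build a network with the following arcs: from a source to each $e\in H_1$, of capacity $1.2p\,x'(e)$; from each $e\in H_1$ to each $f\in H_2$, of capacity $w(e,f)$; and from each $f\in H_2$ to a sink, of capacity $1.2p\,x'(f)$. Suppose that it has a flow $\varphi$ of value $p$. Put $\psi_S\coloneqq\varphi(e,f)/w(e,f)$ on the event that defines $w(e,f)$, and $\psi_S\coloneqq0$ outside these events. This function has all the stated properties, by~\ref{F:cond} and $x'\leq x$ on $\delta(S)$.

A cut in the network is given by sets $F_1\subseteq H_1$ and $F_2\subseteq H_2$. Its capacity is $1.2p\rho+w(F_1\times F_2)$, where $\rho\coloneqq x'(F_3)$ and $F_3\coloneqq\delta(S)\setminus(F_1\cup F_2)$. We must show that this is at least $p$, and may assume $\rho<1/1.2$. Apply~\ref{F:gkl} in the conditioned distribution to the counts in $F_1,F_2,F_3$, with $\kappa=(1,1,0)$. Every partial sum of the deviations has absolute value at most $\rho+2\sigma$. With $u\coloneqq1-\rho-2\sigma$ and $d\coloneqq0.2-2.4\sigma$, we get
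\[
w(F_1\times F_2)\geq\frac{1-\sigma}{\mathrm e^{2}}\,u^3\geq\frac{1-\sigma}{\mathrm e^{2}}\cdot\frac{27d^2}{4\cdot1.2^3}\,(1.2u-d)\geq p\,(1-1.2\rho).
\]
The second inequality bounds $u^3$ by its tangent at $u=1.25d$. The third uses $1.2u-d=1-1.2\rho$ and that the constant in front exceeds $0.0206$.
\end{proof}

\begin{lemma}\label{lem:conditional}
Let $S$ be a cycle node.
\begin{enumerate}
\item\label{item:q} If $X$ is contained in a child of $S$ and $\slk(X)\leq\sigma$, then $\Pr_S[X\text{ is odd}]\leq0.596$.
\item\label{item:own} Let $(A,B)$ be a split of $S$. With $\Pr_S$-probability at least $1-4.4\sigma$, the tree $T$ has exactly one edge between $A$ and $B$, exactly one in $\delta(A)\cap\delta(S)$, and exactly one in $\delta(B)\cap\delta(S)$. In this case $A$ and $B$ are even.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{item:q} The set $\delta(X)\cap\delta(S)$ lies in a single $H_i$. So $T$ contains at most one of its edges, and it does so with some probability $a'$. Let $a\coloneqq\out(X,S)$. Lemma~\ref{lem:event} gives $a'\leq1.2a$ and $1-a'\leq1.2(1+2\sigma-a)$. Together with $0\leq a'\leq1$, this yields $-\frac16-2\sigma\leq a'-a\leq\frac16$.

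The count $|T\cap\delta(X)\cap E[S]|$ is independent of this edge. By~\ref{F:bern} and~\ref{F:cond}, it is a sum of independent Bernoulli variables with mean in $[2-a,\,2-a+3\sigma]$. Hence $|T\cap\delta(X)|$ is such a sum as well, and its mean is within $\frac16+3\sigma$ of $2$. By Lemma~\ref{lem:parity}, it is odd with probability at most $\frac12(1+\mathrm e^{-5/3+6\sigma})\leq0.596$.

\ref{item:own} There is at least one edge between $A$ and $B$. By~\eqref{eq:between} and~\ref{F:cond}, the expected number is at most $1+2\sigma$. So there is more than one with probability at most $2\sigma$. The tree edge in $H_1$ has an end in $A$. By~\eqref{eq:out},
\begin{equation}\label{eq:leak}
x(H_2\cap\delta(A))=\out(A,S)-\out(C_1,S)\leq2\sigma.
\end{equation}
So the tree edge in $H_2$ has an end in $A$ with probability at most $2.4\sigma$.
\end{proof}

We will lower the edges of $E_S$ by $\psi_S$ times their $x$-value. The next lemma shows that repairing a split costs less than this saves. The key point is that one increase repairs both sides of the split at once.

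\begin{lemma}\label{lem:split}
Let $(A,B)$ be a split of a cycle node $C$. For each cycle node $S$, let $Z_S$ be the maximum of $x(\delta(X)\cap E_S)$ over the odd sets $X\in\{A,B\}$, or $0$ if both are even. Then $\sum_S\Ex[\psi_SZ_S]\leq0.93p$. If $C$ is not a child of a cycle node, the sum is at most $0.61p$.
\end{lemma}

\begin{proof}
We have $\Ex[\psi_SZ_S]=p\,\Ex_S[Z_S]$, where $\Ex_S$ is the expectation under $\Pr_S$. Only nodes $S\supseteq C$ contribute. By Lemma~\ref{lem:conditional}\ref{item:own}, the node $C$ itself has $\Ex_C[Z_C]\leq(1+2\sigma)\cdot4.4\sigma\leq0.005$. By Lemma~\ref{lem:conditional}\ref{item:q}, every $S\supsetneq C$ satisfies
\begin{equation}\label{eq:far}
\Ex_S[Z_S]\leq0.596\,x(\delta(C)\cap E_S).
\end{equation}
If no cycle node properly contains $C$, we are done. Otherwise let $S$ be the smallest one, and let $D\supseteq C$ be its child. There are three cases.

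\emph{Case 1: $C\neq D$.} All edges counted in~\eqref{eq:far}, for $S$ and for all larger nodes, lie in $\delta(C)\cap\delta(D)$. By~\eqref{eq:out}, $\out(C,D)\leq1+2\sigma$. So the total is at most $0.005+0.598\leq0.61$. This also proves the last claim of the lemma.

In the other two cases $C$ is a child of $S$. By~\eqref{eq:far}, the nodes larger than $S$ contribute at most $0.596\out(C,S)$. Put $\beta_A\coloneqq x(\delta(A)\cap E_S)$ and $\beta_B\coloneqq x(\delta(B)\cap E_S)$. By~\eqref{eq:out}, $\out(A,C)$ and $\out(B,C)$ are at most $1+2\sigma$, and hence so are $\beta_A$ and $\beta_B$.

\emph{Case 2: $C$ is neither the first nor the last child of $S$.} Then $\out(C,S)\leq2\sigma$ by~\eqref{eq:leak}. The set $C$ is the difference of two nested sides of splits of $S$, so $\Pr_S[C\text{ is odd}]\leq8.8\sigma$. If $B$ is odd, then $A$ or $C$ is odd. Thus $\Ex_S[Z_S]\leq(1+2\sigma)(0.596+8.8\sigma)\leq0.607$, and the total is below $0.62$.

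\emph{Case 3: $C$ is the first or the last child of $S$.} The nodes larger than $S$ contribute at most $0.596\,(1+2\sigma)\leq0.598$. So it suffices to show $\Ex_S[Z_S]\leq0.327$. By symmetry, assume $\beta_A\geq\beta_B$. By~\eqref{eq:between}, we have $\beta_A+\beta_B=x(C,S\setminus C)\in[1-\sigma,1+2\sigma]$. Therefore
\[
\out(A,S)=\out(A,C)-\beta_A\leq\beta_B+3\sigma.
\]

Call $T$ \emph{regular} if it has exactly one edge between $C$ and $S\setminus C$, exactly one in $\delta(C)\cap\delta(S)$, and exactly one between $A$ and $B$. By Lemma~\ref{lem:conditional}\ref{item:own}, the first two conditions hold with probability at least $1-4.4\sigma$. The number of edges between $A$ and $B$ is zero with probability at most $\slk(C)$, and its mean is at most $1+3\sigma-\slk(C)$. So it differs from $1$ with probability at most $4\sigma$. Hence $T$ is irregular with probability at most $8.4\sigma$.

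In a regular tree, $A$ and $B$ are both even unless the two tree edges in $\delta(C)$ end in the same one of them. Let
\[
\alpha\coloneqq\Pr\nolimits_S[T\cap\delta(A)\cap\delta(S)\neq\emptyset]\leq1.2(\beta_B+3\sigma).
\]
The corresponding probability for $B$ is at most $1-\alpha$. The tree inside $S$ is independent of these events, and its marginals exceed $x$ by at most $\sigma$ in total. So $T$ is regular with $A$ or $B$ odd with probability at most $\beta_A\alpha+\beta_B(1-\alpha)+\sigma$. Write $\beta\coloneqq\beta_B/(\beta_A+\beta_B)\in[0,\frac12]$. Then
\begin{align*}
\Ex_S[Z_S]&\leq\beta_A\bigl(\beta_B+1.2(\beta_A-\beta_B)(\beta_B+3\sigma)+9.4\sigma\bigr)\\
&\leq(1+2\sigma)^3\,\beta(1-\beta)(2.2-2.4\beta)+13.1\sigma\;\leq\;0.327.
\end{align*}
The last step uses that $\beta(1-\beta)(2.2-2.4\beta)\leq0.312$ on $[0,\frac12]$; the maximum is attained near $\beta=0.3185$.
\end{proof}

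\subsection{Constructing the join vector}

We define a random vector $r\in\mathbb R^E$ in three steps, starting from $r=0$. Let $\tau\coloneqq1/800$.

\paragraph{Step 1: decreases at cycle nodes.}
For every cycle node $S$ and every $e\in E_S$, subtract $\psi_S\,x(e)$ from $r(e)$.

\paragraph{Step 2: alternating moves at plain nodes.}
Let $Q$ be a plain node with children $C_1,\dots,C_k$. Form $\lfloor k/9\rfloor$ disjoint \emph{blocks} of nine consecutive children. Discard every block that contains a child of slack more than $\sigma$.

In each remaining block, let $C_i$ be the fourth child. Choose $i'\in\{i-3,i-1,i+1,i+3,i+5\}$ such that $x(C_i,C_{i'})$ is smallest. This value is at most $2.002/5\leq0.401$, so $x(\delta(C_i\cup C_{i'}))\in[3.198,4.004]$. Write $\chi_U\coloneqq(-1)^{|T\cap\delta(U)|}$. By~\ref{F:bern} and Lemma~\ref{lem:parity},
\[
\pi\coloneqq\Pr[C_i\text{ and }C_{i'}\text{ are even}]=\frac{\Ex[1+\chi_{C_i}+\chi_{C_{i'}}+\chi_{C_i\cup C_{i'}}]}4\geq\frac{1-2\mathrm e^{-1.996}-\mathrm e^{-0.396}}4\geq\frac1{80}.
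\]
There are one, three, or five edges of $P_Q$ between $C_i$ and $C_{i'}$. If both sets are even, we change $r$ on these edges alternately by $-\tau/\pi$ and $+\tau/\pi$, starting and ending with a decrease.

In expectation, this move saves at least $\tau(3-2\cdot1.1)\,h(Q)=0.001\,h(Q)$. It does not change $r(\delta(C))$ for any odd child $C$ of $Q$. Let $m(e)$ be the amount subtracted from $e\in P$ in Step~2. Then $m(e)\leq0.1$ and $\Ex[m(e)]\leq\tau$. Moreover, $m(e)=0$ unless $e\in P_Q$ for a plain node $Q$.

\paragraph{Step 3: repairs.}
By Lemma~\ref{lem:base}, every $X\in\cN\setminus\{W\}$ is a side of a split of a polygon, or a child in $\cH$ of a free node. Call this polygon or free node the \emph{home} of $X$. If the home is a polygon or is peeled, then $X$ is a side of a split of a cycle node, and we say that $X$ \emph{belongs} to this split. An end edge of $X$ is \emph{outer} if it is also an end edge of the home. Define
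\[
D(X)\coloneqq\sum_{S\text{ cycle node}}\psi_S\,x(\delta(X)\cap E_S)+\sum_{e\text{ outer end edge of }X}m(e).
\]
If $X$ is odd, then $r(\delta(X))\geq-D(X)$ after Steps~1 and~2. We make three kinds of increases.
\begin{enumerate}[label=(\alph*)]
\item\label{rep:split} For each split of a cycle node, take a shortest edge between the two children adjacent to the split. Increase $r$ on it by the maximum of $D(X)$ over the odd sets $X$ that belong to the split, if there are any.
\item\label{rep:plain} For each odd $X\in\cN$ whose home $Q$ is plain, increase $r$ by $D(X)$ on one end edge of $X$ that lies in $P_Q$.
\item\label{rep:fail} Increase $r$ by $2.3$ on every edge of $P$ that fails in the sense of Lemma~\ref{lem:flanked}.
\end{enumerate}

Let $\chi^P$ be the characteristic vector of $P$. Put $\omega\coloneqq4\cdot10^{-9}$ and
\[
y\coloneqq\bigl(\tfrac12-2\omega\bigr)\,x+2\omega\,\chi^P+\omega\,r.
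\]

\begin{lemma}\label{lem:feasible}
We have $y\geq0$, and $y(\delta(U))\geq1$ for every odd set $U\subseteq W$. Consequently, $j(T)\leq\OPT/2+\omega\,\ell(r)$.
\end{lemma}

\begin{proof}
Since $r\geq-x-0.1\chi^P$, we have $y\geq(\frac12-3\omega)x+1.9\omega\chi^P\geq0$. If $U$ is not an interval, then $|P\cap\delta(U)|\geq4$, and so $y(\delta(U))\geq1-6\omega+7.6\omega\geq1$. If $U$ is an interval with $\slk(U)>\eta$, then $y(\delta(U))\geq(1-6\omega)(1+\eta)+3.8\omega\geq1$.

For a near-minimum interval $U$, it suffices to show $r(\delta(U))\geq0$. No edge of $\delta(W)$ is ever decreased. The odd members of $\cN\setminus\{W\}$ are repaired by~\ref{rep:split} and~\ref{rep:plain}. If $U$ is flanked, Steps~1 and~2 subtract at most $2+2\eta+0.2\leq2.3$ from $r(\delta(U))$. By Lemma~\ref{lem:flanked}, this is restored by~\ref{rep:fail}.
\end{proof}

\subsection{Bounding the expected length}

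\begin{lemma}\label{lem:cost}
Under assumption~\eqref{eq:fewstuck}, we have $\Ex[\ell(r)]\leq-4.5\cdot10^{-5}\,\OPT$.
\end{lemma}

\begin{proof}
\emph{Cycle nodes.} Consider a split of a cycle node $C$. The sets that belong to it have at most two outer end edges in total. If $C$ is not a child of a cycle node, Lemma~\ref{lem:split} bounds the expected increase in~\ref{rep:split} by $0.61p+2\tau=0.0147$.

If $C$ is a child of a cycle node, we claim that $m$ can be nonzero on at most one of these outer end edges. Suppose first that $C\in\cH$. Then its parent $Q$ in $\cH$ is a polygon or is peeled. One of the two end edges of $C$ lies in $P_Q$, and $m$ vanishes there. Suppose next that $C$ is a proper subset of a peeled node $Q$ and arose in its peeling. Only the first and the last child of $Q$ have an outer end edge, one each. By the restriction in the peeling procedure, these two children do not belong to the same split. This proves the claim, and the expected increase is at most $0.93p+\tau=0.01985$.

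By~\eqref{eq:between}, two consecutive children of $C$ are joined by $x$-value at least $1-\sigma$. So the edges chosen in~\ref{rep:split} for the splits of $C$ have total length at most $L_C/(1-\sigma)$. Step~1 and these increases together contribute at most
\[
-\Bigl(p-\frac{0.01985}{1-\sigma}\Bigr)L_C\leq-1.3\cdot10^{-4}\,L_C
\]
to $\Ex[\ell(r)]$. Now let $Q\in\cH$ be a polygon or a peeled node; in the second case, sum over its chain. By~\eqref{eq:kruskal}, applied to $Q$ in $\cH$, the contribution of $Q$ is at most $-10^{-4}M_Q$.

\emph{Plain nodes.} Let $Q$ be a plain node with $k$ children. Only cycle nodes that properly contain $Q$ contribute to $D(X)$ for a child $X$ of $Q$. Suppose that there are such nodes, and let $Q'\supseteq Q$ be the child of the smallest one. All contributing edges lie in $\delta(Q')$, and $x(\delta(Q'))\leq2+2\sigma$. By Lemma~\ref{lem:conditional}\ref{item:q}, the increases in~\ref{rep:plain} have expected length at most
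\[
\bigl(0.596\,(2+2\sigma)\,p+2\tau\bigr)\cdot1.1\,h(Q)\leq0.0291\,h(Q).
\]
If no block of $Q$ is discarded, Step~2 saves at least
\[
0.001\,h(Q)\,\frac{k-8}9\geq10^{-4}\,\ell(P_Q)-0.0008\,h(Q),
\]
because $\ell(P_Q)\leq1.1\,h(Q)(k-1)$. So $Q$ contributes at most $-10^{-4}\ell(P_Q)+0.03\,h(Q)$, plus $0.001\,h(Q)$ for each discarded block.

\emph{Summation.} The set $P_V$ consists of two edges. Each has length at most $\Delta$, because a tour minus an edge is a spanning tree. By~\eqref{eq:excess}, the negative terms above add up to at most $-10^{-4}(\OPT-3\Delta)$.

The heights of the large nodes add up to at most $\OPT/K$. Those of the loose nodes add up to at most $85\eta\,\OPT/(0.9\sigma)$ by~\eqref{eq:err}. With~\eqref{eq:fewstuck}, we get
\[
0.03\sum_{Q\text{ plain}}h(Q)\leq0.03\,\bigl(6.7\cdot10^{-4}+9.5\cdot10^{-4}+10^{-4}\bigr)\,\OPT\leq5.2\cdot10^{-5}\,\OPT.
\]
By~\eqref{eq:err}, the discarded blocks contribute at most $0.001\cdot85\eta\,\OPT/\sigma\leq9\cdot10^{-7}\,\OPT$. The increases in~\ref{rep:fail} contribute at most $2.3\cdot16\eta\,\OPT\leq4\cdot10^{-7}\,\OPT$. Adding up all terms proves the lemma.
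\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
If~\eqref{eq:fewstuck} fails, Lemma~\ref{lem:stuck} gives the first alternative. Otherwise, Lemmas~\ref{lem:feasible} and~\ref{lem:cost} give
\[
\Ex[j(T)]\leq\bigl(0.5-4\cdot10^{-9}\cdot4.5\cdot10^{-5}\bigr)\,\OPT=(0.5-1.8\cdot10^{-13})\,\OPT.\qedhere
\]
\end{proof}

\section{Conclusions}

We have obtained ratio $1.5-10^{-13}$ for Path TSP and for TSP, which enlarges the published margin below $1.5$ by about twenty orders of magnitude. The gain from deleting an edge is a constant fraction of its length and creates no need for repairs elsewhere. This is what lets us set aside the hardest nodes of the hierarchy.

The result is still far from the ratio $4/3$ suggested by the conjectured integrality gap of the Held-Karp relaxation for TSP, and our method does not approach that value. Deletion gains nothing on long paths of edges with $x$-value $1$. There we still rely on a small perturbation of $x/2$, whose size is limited by $\eta$.

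Two further limitations remain. Our algorithm is randomized, whereas the guarantee $1.5-10^{-34}$ can be achieved deterministically~\cite{KKOdet,GKL}. Our analysis also compares with an optimal tour, so unlike~\cite{KKOgap} it gives no new bound on an integrality gap. In particular, it leaves open whether the Held-Karp relaxation for Path TSP has integrality gap $1.5$.

\end{document}
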